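\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[Counting unknotting crossing changes]
{A genus bound for the number of\\ unknotting crossing changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A knot may be unknotted by several inequivalent crossing changes. Coward and Lackenby showed that for a knot of genus one there are at most two. We prove a uniform bound in every genus: a nontrivial knot of genus $g$ has at most $\exp(Cg^{26})$ unknotting crossing changes, where $C$ is an absolute constant. The hyperbolic length of the crossing arc is bounded by a polynomial in $g$, and homotopic arcs on minimal genus Seifert surfaces are shown to have isotopic crossing circles.
\end{abstract}

\maketitle

\section{Introduction}

A crossing change passes one strand of a knot through another. It is guided by an arc joining the two strands. This arc can be arbitrarily complicated, so it is difficult to control the set of all crossing changes which turn a given knot into the unknot.

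Scharlemann and Thompson \cite{ST2} and Kobayashi \cite{Ko} showed that an unknotting crossing change untwists a Hopf band in some minimal genus Seifert surface. Using this, Coward and Lackenby \cite{CL} proved that a genus one knot has at most one unknotting crossing change, except for the figure eight knot, which has two. For higher genus they conjectured that each knot has finitely many \cite[Conjecture 1.3]{CL}; see also \cite{L3}. Lackenby \cite{L2} had proved the corresponding finiteness for generalized crossing changes of order at least two. Unknotting crossings have also been located for algebraic knots with an essential Conway sphere \cite{GL} and for alternating knots \cite{Mc}.

The genus one theorem says more than finiteness, since one bound serves for infinitely many knots. In this paper we show that this stronger statement holds in every genus. The bound does not involve the crossing number, the volume, the companions or the number of Seifert surfaces of the knot.

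Section \ref{prelim} collects definitions and known results. The main theorem is stated in section \ref{result}, together with the two theorems on which it rests, and is deduced from them in section \ref{count}. In section \ref{length} we bound the length of a crossing arc. In section \ref{homotopy} we compare arcs which lie on different Seifert surfaces. Section \ref{summary} is a summary.

\section{Crossing changes and Seifert surfaces}\label{prelim}

Let $K$ be a knot in $S^3$ with exterior $X$. A {\em crossing disk} is a disk which meets $K$ in two points of opposite sign. Its boundary is a {\em crossing circle}, and an arc in the disk joining the two points is a {\em crossing arc}. A {\em crossing change} is $\pm1$ surgery on a crossing circle. Following \cite{CL}, two crossing changes are {\em equivalent} if they have the same sign and their circles are isotopic in $X$. Arcs are regarded as properly embedded in $X$, and their endpoints may move in $\partial X$ during a homotopy. An arc $\alpha$ in a Seifert surface determines a crossing circle, namely the boundary of a thin disk meeting the surface transversely in $\alpha$.

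We use sutured manifolds $(M,\gamma)$ as in \cite{G1, Sc}, and draw annular sutures as curves. Cutting $X$ along a Seifert surface $F$ gives a sutured manifold in which $R_-$ and $R_+$ are copies of $F$. It is taut if and only if $F$ has minimal genus. A {\em product disk} is a properly embedded disk meeting $\gamma$ twice. Decomposition along a product disk preserves tautness \cite[Lemma 3.12]{G1}. As usual, no boundary curve of a decomposing surface bounds a disk in $R_\pm$, and no component is a disk with boundary in $R_\pm$.

\begin{thm}[{\cite[Proposition 3.1]{ST2}, \cite[section 2]{CL}}]\label{hopf}
Suppose a crossing change lowers the genus of $K$. Then $K$ has a minimal genus Seifert surface $F$, obtained by plumbing a Hopf band onto another surface, such that the crossing change untwists this band along its cocore $\alpha$. The complement of $F$ contains a product disk $E$ joining $\alpha$ on one side of $F$ to an arc $\alpha^*$ on the other. In $F$ these arcs have the same endpoints and disjoint interiors, the two ends of $\alpha^*$ lie on opposite sides of $\alpha$, and $\alpha\cup\alpha^*$ is isotopic to the core of the Hopf band.
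\end{thm}

We call $\alpha$ a {\em Hopf arc} for the crossing change.

\begin{thm}[{\cite[Corollary 3.2]{ST1}}]\label{tori}
If $K$ has genus at least two, then an arc of an unknotting crossing change can be isotoped off any companion torus.
\end{thm}

\begin{thm}[{\cite[Theorem 1.8 and its proof]{G2}}]\label{gabai}
Let $Y$ be a compact oriented irreducible $3$-manifold bounded by tori, let $T$ be one of them, and let $F_0$ be a taut surface disjoint from $T$. Suppose every torus which cobounds a region of $Y-F_0$ with $T$ is parallel to $T$. Then there is a sequence of taut sutured manifold decompositions of $Y$, along surfaces disjoint from $T$ and starting with $F_0$, with the following properties.
\begin{enumerate}
\item The component of the last manifold which contains $T$ is $T\times[0,1]$, where $T=T\times 0$, and $T\times1$ carries at least two parallel essential sutures.
\item $F_0$ remains norm minimizing after Dehn filling $T$ along any slope other than the slope of these sutures.
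\end{enumerate}
\end{thm}

\section{Statement of Main Theorem: A bound in terms of genus}\label{result}

\begin{thm}\label{main}
There is an absolute constant $C$ such that the following hold for every knot $K$ of genus $g\ge1$.
\begin{enumerate}
\item Up to equivalence, at most $\exp(Cg^{26})$ crossing changes turn $K$ into the unknot.
\item If $K$ is hyperbolic, then up to equivalence at most $\exp(Cg^{26})$ crossing changes lower its genus by two or more.
\end{enumerate}
\end{thm}

In particular (1) implies the conjecture of Coward and Lackenby.

Let $X_0$ be the piece of the JSJ decomposition of $X$ which contains $\partial X$. Suppose $X_0$ is hyperbolic, and take the maximal horoball neighborhood of the cusp of $K$. A lift of an essential arc in $X_0$ with ends on $\partial X$ determines two horoballs in $\mathbb H^3$. We call the distance between them the {\em length} of the arc.

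\begin{thm}\label{short}
There is an absolute constant $C_0$ with the following property. Suppose $K$ has genus $g$ and $X_0$ is hyperbolic. Let $\alpha$ be a Hopf arc for a crossing change which lowers the genus by at least two, and suppose $\alpha$ is homotopic into $X_0$. Then $\alpha$ has length at most $C_0g^{26}$.
\end{thm}

Length only controls homotopy classes. The next theorem, which holds for every knot, passes from homotopy to isotopy. It spares us from counting Seifert surfaces.

\begin{thm}\label{isotopic}
Let $\alpha\subset F$ and $\alpha'\subset F'$ be essential arcs in two minimal genus Seifert surfaces for $K$. If they are homotopic in $X$, then their crossing circles are isotopic in $X$.
\end{thm}

\section{Counting crossing changes}\label{count}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Theorem 1.1]{CL} we may assume $g\ge2$. We may also assume that there is at least one crossing change to count. In both parts the genus drops by at least two.

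First we check the hypotheses of Theorem \ref{short} in case (1). If $X_0$ is not hyperbolic, then $K$ is a torus knot, a cable knot or a composite knot. A torus knot has unknotting number $g$ \cite{KM}. A cable or composite knot has nonzero winding number in a knotted solid torus. By Theorem \ref{tori} this is still true after the crossing change, so the result is knotted. Hence $X_0$ is hyperbolic. By Theorem \ref{tori} again, no lift of a JSJ torus to the universal cover separates the ends of a lift of a Hopf arc. So every Hopf arc is homotopic into $X_0$.

Next we bound the area of the maximal cusp torus of $K$. Filling this cusp of $X_0$ along the meridian gives either $S^3$ or the complement in $S^3$ of some disjoint nontrivial knot exteriors. In the second case the boundary is compressible. So the meridian has length at most $2\pi$ by the Gromov--Thurston theorem \cite{BH}. The longitude has length at most $2\pi(2g-1)$; see (\ref{cusp}) below. Thus the area is less than $8\pi^2g$.

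Put $L=C_0g^{26}$, and place one horoball at height $1$ in the upper half-space. Horoballs within distance $L$ of it have diameter at least $e^{-L}$, so their centers are at least $e^{-L}$ apart. Disks of radius $e^{-L}/2$ about these centers embed disjointly in the cusp torus. Therefore there are at most $32\pi g\,e^{2L}$ homotopy classes of arcs of length at most $L$.

Choose a Hopf arc for each crossing change. By Theorem \ref{short} it belongs to one of these classes. By Theorem \ref{isotopic} the class determines the crossing circle. Allowing for two signs, there are at most $64\pi g\,e^{2L}$ crossing changes.
\end{proof}

\section{Proof of Theorem \ref{short}}\label{length}

Let $K'$ be the knot obtained by the crossing change, so that $g(K')\le g-2$. Take $F,E,\alpha,\alpha^*$ from Theorem \ref{hopf}, and let $\ell$ be the length of $\alpha$. We will show that if $\ell$ is large, then $E$ comes very close to itself on both of its sides. We will then show that this is incompatible with the drop in genus.

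\subsection{Cutting along the product disk}
Let $(M,\gamma)$ be the complement of $F$, and let $p,q$ be the endpoints of $\alpha$. Regard $E$ as a rectangle with vertical sides over $p$ and $q$, bottom edge $e_-=\alpha\subset R_-$ and top edge $e_+=\alpha^*\subset R_+$. Denote the other copies of these arcs by
\[ f_-=\alpha^*\subset R_-,\qquad f_+=\alpha\subset R_+ .\]

Decomposing along $E$ gives a taut sutured manifold $(M_0,\gamma_0)$. Its boundary contains two copies $E_1,E_2$ of $E$, and $\gamma_0$ crosses each of them horizontally. We number them so that $f_-$ runs from the bottom $p$-corner of $E_1$ to the bottom $q$-corner of $E_2$. The roles of $\alpha$ and $\alpha^*$ are exchanged in $R_+$, so $f_+$ runs from the top $p$-corner of $E_2$ to the top $q$-corner of $E_1$. Joining these corners by diagonals $d_i\subset E_i$, we obtain a simple closed curve
\[ b=f_-\cup d_2\cup f_+\cup d_1\subset\partial M_0 .\]
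It meets $\gamma_0$ twice, at the centers of $E_1$ and $E_2$.

\begin{lemma}\label{band}
$(M_0,\gamma_0)$ is the complement of a taut Seifert surface $F_0$ for a link $L_0$ in $S^3$. The curve $b$ bounds a disk in $N(F_0)$ meeting $F_0$ in a nonseparating arc $\beta$. Cutting $F_0$ along $\beta$ gives a Seifert surface $F_1$ for $K'$ of genus $g-1$.
\end{lemma}

\begin{proof}
The crossing circle is isotopic to the core $c$ of the Hopf band, and the surgery which untwists the band has the slope given by $F$. Thus $F$ compresses along $c$ to a Seifert surface $F_1$ for $K'$ of genus $g-1$. The complement of $F_1$ is $M$ with $2$-handles attached along the two copies $c_\pm\subset R_\pm$ of $c$.

The curve $c_\pm$ consists of $f_\pm$ and an arc running once over the $1$-handle $N(E)$. Cancel this $1$-handle with the $2$-handle on $c_+$. This leaves $M_0$, and the other three strands on the $1$-handle are replaced by parallel copies of $f_+$. So $c_-$ becomes $b$, and $\gamma$ becomes the curve $\gamma_1$ obtained from $\gamma_0$ by a band move along the arc $b\cap R_+(\gamma_0)$.

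Let $W$ be the complement of $M_0$ in the $3$-sphere containing $K'$. It is $N(F_1)$ together with a $1$-handle whose belt circle is $b$. The cocore of this handle is a product disk in $(W,\gamma_0)$, and decomposing along it gives the product $(N(F_1),\gamma_1)$. Hence $(W,\gamma_0)$ is a product $F_0\times I$, where $F_0$ is $F_1$ with a band attached. Since $(M_0,\gamma_0)$ is taut, so is $F_0$.
\end{proof}

Some curve in $F_0$ links $b$ once. Therefore $b$ is nonzero and primitive in $H_1(M_0)$.

\subsection{A pleated surface}
Isotope the JSJ tori to meet $F$ minimally. Each piece of $F$ is then essential in its JSJ piece. So an arc of $F$ which meets the tori minimally lifts to a path crossing no lifted torus twice. Since $\alpha$ and $\alpha^*$ are homotopic into $X_0$, we may assume they lie in the component $S$ of $F\cap X_0$ which contains $\partial F$.

Extend $\alpha\cup\alpha^*$ to an ideal triangulation of $S$ and straighten it in $X_0$. This gives a $\pi_1$-injective pleated map $j\colon S\to X_0$ \cite{Th}. The induced metric on $S$ is complete and hyperbolic, of area at most $2\pi(2g-1)$. The map $j$ does not increase distances, and it sends the geodesics $\alpha$ and $\alpha^*$ to the same geodesic of $X_0$.

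We recall the cusp estimate of \cite[section 5]{Ag}. At each cusp of the universal cover of $S$ lying over $K$ there is a horodisk which maps into the corresponding horoball, with depth preserved along the edges running into that cusp. Distinct cusps go to distinct horoballs, so these horodisks have disjoint interiors. They cover a cusp neighborhood in $S$ whose area equals its boundary length $h$. Every slope on a maximal cusp has length at least $1$, so
\begin{equation}\label{cusp}
1\le \text{length of the longitude of }K\le h\le 2\pi(2g-1).
\end{equation}

Fix a lift $\tilde E$ of $E$ to the universal cover $\tilde X$. Its edges $\tilde e_\pm$ lie in lifts $\tilde S_\pm$ of $S$, and both map to one geodesic $z$ in $\mathbb H^3$. Parametrize $\tilde e_-,\tilde e_+$ and $z$ compatibly by arc length, so that $z(0)$ and $z(\ell)$ lie on the boundaries of the horoballs at the ends of $z$. A simple geodesic which crosses a closed horocycle of length $1$ runs straight into the cusp. Hence
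\begin{equation}\label{depth}
\text{for $0\le s\le\ell$, the point $\tilde e_\pm(s)$ has depth at most $\log h$ in each horodisk.}
\end{equation}

Put $\delta=1/(100g)$. A lift of $b$ is a chain of lifts of $f_-,d_2,f_+,d_1$, which we call its {\em segments}. Each segment straightens to a translate of $z$.

\begin{lemma}\label{pingpong}
Suppose $\ell>\log4$. Then $b$ represents a loxodromic element of $\pi_1(X_0)$. Let $z_1,z_2$ be the geodesics of two different segments of one lift of $b$. If $w\in z_1$ has depth at most $\log h+\delta$ in the horoballs at the ends of $z_1$, then $d(w,z_2)>2\delta$.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be the meridians fixing the two ends of $z_1$. The arcs $f_-$ and $e_+$ are copies of the same arc of $F$, as are $f_+$ and $e_-$. So the geodesics of consecutive segments differ by the meridian at their common end, or by its inverse. Therefore $z_2$ is the image of $z_1$ under a nonempty alternating word in $x^{\pm1}$ and $y^{\pm1}$, and $b$ is represented by such a word of length four.

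Let $z_1$ run from $0$ to $\infty$, and let the horoball at $\infty$ have height $1$. Then $x$ is a translation of length at least $1$. It has a fundamental domain $D_x$ which is an open vertical slab centered on $z_1$, and the complement of $D_x$ lies outside the hemisphere of radius $1/2$ about $0$. By symmetry, the complement of the corresponding domain $D_y$ lies inside the hemisphere of radius $2e^{-\ell}<1/2$. By the ping-pong argument, every nonempty reduced word moves $D=D_x\cap D_y$ off itself, and every cyclically reduced word containing both letters is loxodromic.

Now $z_1\subset D$, so $z_2$ misses $D$. The distance from $w$ to $\partial D$ is at least $\operatorname{arcsinh}(e^{-\delta}/(2h))$, which exceeds $2\delta$ by (\ref{cusp}).
\end{proof}

A {\em bridge} consists of a number $s\in[0,\ell]$, a lift $\tilde E'\ne\tilde E$ of $E$, and geodesic segments $\tau_\pm\subset\tilde S_\pm$ of length less than $\delta$, joining $\tilde e_\pm(s)$ to the edges of $\tilde E'$, whose interiors miss all lifts of $E$. A bridge lies on one of the two sides of $\tilde E$.

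\begin{lemma}\label{bridges}
There is an absolute constant $C_0$ such that if $\ell>C_0g^{26}$, then there is a bridge on each side of $\tilde E$.
\end{lemma}

\begin{proof}
We first compare the thin parts of $S$ and $X_0$, following Thurston. We claim that there is $\eta=\eta_0g^{-4}<\delta$, with $\eta_0$ absolute, such that if $X_0$ has an essential loop shorter than $\eta$ at $j(w)$, then $S$ has an essential loop shorter than $\delta$ at $w$.

Suppose $S$ has no such loop, and suppose the loops at $w$ of length at most $2r$ generate a cyclic group. The Dirichlet domain of this group is bounded by at most two geodesics, each at distance at least $\delta/2$ from the center. So it contains sectors of total angle at least $\delta$. The parts of these sectors of radius less than $r$ embed in $S$, and so $\delta(\cosh r-1)\le2\pi(2g-1)$. Thus for some $r$ with $e^r=O(g^2)$ there are two noncommuting loops at $w$ of length at most $2r$. Consequently $j(w)$ is within distance $r$ of the thick part of $X_0$, taken with the Margulis constant $1/10$. A point with an essential loop shorter than $\eta$ is at distance at least $\frac12\log(1/\eta)-O(1)$ from the thick part \cite{BM, FPS}. The claim follows.

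Next let $\phi\neq1$ be a deck transformation preserving both $\tilde S_-$ and $\tilde S_+$. Then $\tilde E$ and $\phi\tilde E$ are distinct and lie in the same lift of $M$. Another lift of $E$ separates them if and only if its bottom edge separates $\tilde e_-$ from $\phi\tilde e_-$ in $\tilde S_-$. The same is true for top edges. Let $\tilde E_\phi$ be the separating lift nearest to $\tilde E$, or $\phi\tilde E$ if there is none. We will find $\phi$ such that $\tilde E_\phi$ and $\tilde E_{\phi^{-1}}$ give bridges on opposite sides.

{\em Case 1: there is no essential loop shorter than $\eta$ at any $z(s)$, $0\le s\le\ell$.}
Then the same holds in $S$ at the points $\tilde e_\pm(s)$. The part of the unit tangent bundle of $S$ over such points is covered by $O(g\eta^{-3})=O(g^{13})$ balls of radius $\eta/10$. To each integer $s\in[0,\ell]$ assign a pair of balls containing the tangent vectors at $\tilde e_-(s)$ and $\tilde e_+(s)$. If $C_0$ is large, two integers $s\ne s'$ receive the same pair.

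So there are deck transformations $\phi_\pm$ preserving $\tilde S_\pm$ which carry the tangent vector at $\tilde e_\pm(s')$ to within $\eta/5$ of the one at $\tilde e_\pm(s)$. The element $\phi_-^{-1}\phi_+$ moves $z(s')$ by less than $\eta$, so it is trivial. Put $\phi=\phi_-=\phi_+$; it is nontrivial since $|s-s'|\ge1$. Then $\tilde E_\phi$ gives a bridge at $s$, and $\tilde E_{\phi^{-1}}$ gives a bridge at $s'$. The geodesics $\tilde e_-$ and $\phi\tilde e_-$ are disjoint and run close together in the same direction. If $\phi\tilde e_-$ is on the left of $\tilde e_-$, then $\tilde e_-$ is on the right of $\phi\tilde e_-$, and so $\phi^{-1}\tilde e_-$ is on the right of $\tilde e_-$. Hence the bridges are on opposite sides.

{\em Case 2: there is an essential loop shorter than $\eta$ at some $z(s)$, $0\le s\le\ell$.}
By the claim there are nontrivial elements $a_\pm$ preserving $\tilde S_\pm$ and moving $\tilde e_\pm(s)$ by less than $\delta$. These points are not beyond a closed horocycle of length $1$ in $S$. So $a_\pm$ acts on $\tilde S_\pm$ as a hyperbolic translation, and by the collar lemma its axis crosses $\tilde e_\pm$. Both elements move $z(s)$ by less than $\delta$, so they belong to the group of one Margulis tube or cusp.

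We claim that $a_-$ and $a_+$ have a common nontrivial power. This is clear for a tube. For a cusp, pass to the corresponding cover $T^2\times\mathbb R$ of $X_0$. The embedded planes $\tilde S_\pm$ project to properly embedded open annuli, which are disjoint or equal. They avoid a neighborhood of the cusp, because $a_\pm$ is not peripheral in $S$. A level torus far from the cusp separates the core of each annulus from its ends, so it meets each annulus in an essential curve. Hence $a_-$ and $a_+$ have the same slope.

After inverting $a_+$ if necessary, let $\phi$ be a common positive power. The geodesic $a_\pm\tilde e_\pm$ passes within $\delta$ of $\tilde e_\pm(s)$, and it either equals $\phi\tilde e_\pm$ or separates it from $\tilde e_\pm$. So $\tilde E_\phi$ gives a bridge at $s$. Likewise $\tilde E_{\phi^{-1}}$ gives a bridge on the other side.
\end{proof}

\subsection{An index count}
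The next lemma uses Scharlemann's index of a parameterizing surface \cite[section 7]{Sc}. We apply it to singular surfaces, as Lackenby did in \cite{L1}. Taylor \cite{Ta} has related inequalities for $2$-handle additions, and bands in fiber surfaces are studied in \cite{BIRS}.

\begin{lemma}\label{nobridge}
If $\ell>\log4$, then one side of $\tilde E$ has no bridge.
\end{lemma}

\begin{proof}
Suppose both sides have bridges. Push $b$ into $M_0$ to obtain a knot $\kappa$. Let $T=\partial N(\kappa)$, and let $A$ be the annulus from $b$ to $T$ traced by the push. Write $\mu$ for the meridian of $T$ and $\lambda$ for the slope of $A$. Let $Y$ be the exterior of $L_0\cup\kappa$.

{\em Step 1: Theorem \ref{gabai} applies to $(Y,T,F_0)$, and the final sutures have slope $\lambda$.}

Since $b\ne0$ in $H_1(M_0)$, no sphere separates $\kappa$ from $\partial M_0$. As $M_0$ is irreducible and $F_0$ is taut, $Y$ is irreducible. Let $T'\subset M_0$ be a torus bounding a region $V\subset M_0$ which contains $\kappa$. For the same reason $T'$ is incompressible in $M_0-\kappa$. So we may assume that it meets $A$ in core curves, and then $\kappa$ is parallel in $V$ to an essential curve of $T'$. By Lemma \ref{pingpong}, $b$ lies in no $\mathbb Z^2$ subgroup of $\pi_1(X)$. Since $\pi_1(M_0)$ injects into $\pi_1(X)$, the torus $T'$ compresses in $V$, and $V$ is a solid torus. Since $b$ is primitive in $H_1(M_0)$, the knot $\kappa$ is a core of $V$. So $T'$ is parallel to $T$.

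After $\lambda$ surgery on $\kappa$, the disk bounded by $b$ extends to a sphere meeting $F_0$ in $\beta$. Cutting along this sphere and capping off gives $S^3$, containing the surface $F_1$. Replace $F_1$ by a minimal genus Seifert surface for $K'$ and reglue. The new surface has the same boundary and homology class as $F_0$. Its norm is $2g(K')\le2g-4$, while that of $F_0$ is $2g-2$. By Theorem \ref{gabai}(2), the sutures have slope $\lambda$.

{\em Step 2: two singular disks.}

For each bridge, join the ends of $\tau_-$ to those of $\tau_+$ by arcs in $\tilde E$ and $\tilde E'$. The resulting loop lies in one lift of $M_0$, which is simply connected. So we obtain singular disks $Q_1,Q_2$ in $M_0$, each with two sides in $E_1\cup E_2$. Each side crosses $\gamma_0$ once and $b$ once. We arrange that the side of $Q_i$ coming from $\tilde E$ passes through the center of $E_i$, and that the curves are otherwise in general position. We claim that
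\begin{equation}\label{once}
\text{a lift of $b$ meets a lift of $\partial Q_i$ at most once.}
\end{equation}
Indeed, each segment meets the lifted loop at most once. If it does meet it, then the geodesic of the segment contains a point within $\delta$ of $z(s)$. By (\ref{depth}) this point has depth at most $\log h+\delta$ in the horoballs at the ends of that geodesic. By Lemma \ref{pingpong} this cannot happen for two segments of one lift of $b$.

{\em Step 3: a surface of small index.}

For a map of a compact surface $Q$ to a sutured manifold $(N,\gamma)$, taking $\partial Q$ to $\partial N$, the {\em index} is
\[ I(Q)=|\partial Q\cap\gamma|-2\chi(Q).\]
Boundary curves on $T$ contribute nothing to the first term.

Let $t$ be the number of points of $(\partial Q_1\cup\partial Q_2)\cap b$. Make the disks vertical in a collar of $\partial M_0$ containing $N(\kappa)$. Removing $N(\kappa)$ punctures them $t$ times, and the punctured disks meet $A$ in $t$ arcs. Cut and paste along all these arcs with the same handedness. That is, using the orientation of $\partial M_0$, we always turn left from $\partial Q_i$ onto $b$, or we always turn right. The result is a connected singular surface $Q$, possibly nonorientable, with $\chi(Q)=2-t$. It has a single boundary curve $\rho$ on $T$, of slope $\lambda\pm t\mu$.

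The diagonals $d_1$ and $d_2$ slope in opposite directions in $E$, and $E_1$ and $E_2$ inherit opposite orientations from $\partial M_0$. So the three curves $\gamma_0$, $b$ and $\partial Q_i$ have the same cyclic order at the two centers. We may therefore choose the handedness so that, at both centers, the lower half of $\partial Q_i$ is joined to the lower half of $b$, and the upper half to the upper half. This removes four of the six intersections with $\gamma_0$. Hence
\begin{equation}\label{index}
I(Q)=2-2(2-t)=2t-2 .
\end{equation}

The surface $Q$ also has the following property.
\begin{itemize}
\item[($*$)] Every loop in $Q$ based on $\rho$ whose image lies in $\pi_1(T)$ preserves orientation.
\end{itemize}
To see this, note that $M_0-\kappa$ is homotopy equivalent to the union of $M_0$ and $T$ along $b=\lambda$. Correspondingly, $Q$ is homotopy equivalent to $\rho$ with two disks attached at the $t$ points where $\rho$ crosses $\lambda$. A reduced loop which does not stay in $\rho$ alternates between paths in $\rho$ and chords joining distinct attaching points of a disk. By (\ref{once}) no chord is homotopic into $b$. A path in $\rho$ between consecutive chords winds a nonzero number of times in the direction of $\mu$, so it is not homotopic into $\lambda$. By the normal form theorem for amalgamated products, the loop does not lie in $\pi_1(T)$. Thus the loops in ($*$) are powers of the boundary curve $\rho$, and they preserve orientation.

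{\em Step 4: following the decompositions.}

Call a connected singular surface {\em admissible} if $\rho$ is its only boundary curve on $T$, it satisfies ($*$), and its index is at most $2t-2$. By (\ref{index}) there is one in $Y$ cut along $F_0$. Let $(N,\gamma)\to(N',\gamma')$ be a later decomposition in the sequence, along a surface $\Sigma$. We show that if $N$ contains an admissible surface, then so does $N'$.

Choose an admissible $Q$ transverse to $\Sigma$ for which the preimage of $\Sigma$ has the fewest arcs, and then the fewest circles. Cut $Q$ along this preimage. Each arc raises $\chi$ by one and creates two intersections with the sutures, so the total index is unchanged. The piece containing $\rho$ inherits ($*$). So it is admissible unless another piece has negative index. Such a piece is a disk $\Delta$ with boundary in, say, $R_+(\gamma')$. By tautness $\partial\Delta$ is null-homotopic in $R_+(\gamma')$. The surface $R_+(\gamma')$ is made of a copy of $\Sigma$ and pieces of $R_+(\gamma)$, glued along arcs and essential circles of $\partial\Sigma$.

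If $\partial\Delta$ maps into $\Sigma$, then it is null-homotopic in $\Sigma$, and we can remove a circle by redefining the map on $\Delta$. Otherwise $\partial\Delta$ alternates between arcs in $\Sigma$ and arcs in $R_+(\gamma)$. Since it is null-homotopic, one of these arcs is homotopic within its piece into a gluing curve. If this arc lies in $R_+(\gamma)$, push it across $\partial\Sigma$. If it lies in $\Sigma$, boundary compress $Q$ along it and keep the component containing $\rho$. The compression lowers the index by two, and a discarded component has index at least $-2$. In each case we obtain an admissible surface with fewer arcs. This contradicts the choice of $Q$.

Hence there is an admissible surface $Q$ in the final piece $T\times[0,1]$. By ($*$) it is orientable. So its boundary on $T\times1$ is homologous to $\pm\rho$, and it crosses each suture at least $t$ times. There are at least two sutures, and $\chi(Q)\le0$. Therefore $I(Q)\ge2t$, a contradiction.
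\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
We may take $C_0>\log4$. If $\ell>C_0g^{26}$, then Lemmas \ref{bridges} and \ref{nobridge} contradict each other.
\end{proof}

\section{Proof of Theorem \ref{isotopic}}\label{homotopy}

We move $F$ toward $F'$ by Kakimizu's cut and paste construction \cite{Ka}. The point is to show that each new surface still contains the homotopy class of the arc. This class is recorded by the two components $u,v$ of $\partial\tilde X$ which a lift of $\alpha$ joins. A lift of a minimal genus Seifert surface separates $\tilde X$ and meets each component of $\partial\tilde X$ in at most one line. In particular $u\ne v$, and a lift which meets both $u$ and $v$ contains a unique homotopy class of paths joining them.

\begin{lemma}\label{disjoint}
Let $G$ be a minimal genus Seifert surface disjoint from $F$, with a lift $\tilde G$ meeting $u$ and $v$. Then $G$ contains an embedded arc which lifts to a path in $\tilde G$ from $u$ to $v$, and whose crossing circle is isotopic to that of $\alpha$.
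\end{lemma}

\begin{proof}
Finitely many lifts of $F$ and $G$ separate the lift of $\alpha$ from $\tilde G$, and all of them meet $u$ and $v$. We move the arc from each to the next. Two consecutive lifts cobound a lift of a component $N$ of $X$ cut along $F\cup G$. So the current arc is the bottom of a singular rectangle in $N$, with embedded vertical sides in $\partial X$ and top in the next surface. Only the top part of its boundary has double points. Apply the loop theorem \cite[Theorem 4.10]{He}, excluding loops which run over the bottom an even number of times. We obtain a product disk with the same bottom and sides. Sliding across a product disk is an isotopy of crossing circles; compare \cite[Remark 2.4]{CL}.
\end{proof}

Now isotope $F$ and $F'$ so that their boundaries are disjoint and they meet transversely in as few curves as possible. These curves are essential in both surfaces. Orient both surfaces compatibly with $K$.

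\begin{lemma}\label{sides}
Let $\Pi$ and $\Pi'$ be lifts of $F$ and $F'$, and let $l,l'$ be distinct lines of $\Pi\cap\Pi'$. Orient $l$. Then $l'$ lies to the left of $l$ in $\Pi$ if and only if it lies to the left of $l$ in $\Pi'$.
\end{lemma}

\begin{proof}
Let $a,a'$ generate the stabilizers of $l,l'$. Suppose first that they have a common nontrivial power. Then $l$ and $l'$ bound a strip in $\Pi$, which the lifts of $F'$ cut into smaller strips. A path across the strip gives a closed path in the tree dual to the lifts of $F'$. So one of the smaller strips has both edges on the same lift of $F'$. It covers an annulus in $F$ which is parallel into $F'$, contrary to minimality.

Thus, for large $k$, the cover of $F$ corresponding to $\langle a^k,a'^k\rangle$ has a pair of pants as its core, with $l/\langle a^k\rangle$ and $l'/\langle a'^k\rangle$ as two boundary curves. By \cite{Sco} this pair of pants embeds in a finite cover of $F$, of degree $n$, say. Cut this cover along the two curves. In the pair of pants choose an embedded arc $\omega$ joining them, which lifts to a path from $l'$ to $l$. A regular neighborhood $B$ of $\omega\cup l/\langle a^k\rangle$ is an annulus, and its frontier is an arc. Do the same for $F'$, obtaining $n'$, $\omega'$ and $B'$. We may give the lifts of $\omega$ and $\omega'$ the same endpoints, so that these arcs are homotopic in $X$.

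Put $Z=\partial X\cup(F\cap F')$. After a homotopy of the two cut surfaces as maps to $(X,Z)$, the annuli $B$ and $B'$ are mapped in the same way. If the lemma fails, they have opposite orientations. Remove them and glue what remains along their frontiers. This gives an oriented singular surface without disk or sphere components. It represents $(n+n')[F]\in H_2(X,Z)$, and its Euler characteristic is $(n+n')\chi(F)+1$. So the Gromov norm of $[F]$ in $H_2(X,Z)$ is less than $2|\chi(F)|$.

The components of $Z$ and of $\partial X$ have amenable fundamental groups. By Gromov's equivalence theorem \cite[Theorem 2]{BB}, both $H^2_b(X,Z)$ and $H^2_b(X,\partial X)$ map isometrically onto $H^2_b(X)$. By duality, $[F]$ has the same norm in $H_2(X,Z)$ as in $H_2(X,\partial X)$. The latter norm is $2|\chi(F)|$ by \cite[Corollary 6.18]{G1}, a contradiction.
\end{proof}

Choose one lift of $F$ and one lift of $F'$ to the infinite cyclic cover of $X$. Each divides that cover into a lower and an upper half. Let $U,U'\subset\tilde X$ be the preimages of the two lower halves.

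\begin{lemma}\label{connected}
If two interior points of $U\cap U'$ are joined by a path in $U$ and by a path in $U'$, then they are joined by a path in $U\cap U'$.
\end{lemma}

\begin{proof}
Let $\sigma$ and $\sigma'$ be the two paths, pushed off the frontiers of $U$ and $U'$ respectively. They bound a singular disk $D$ in $\tilde X$. The preimages of the two frontiers are two families of curves in $D$, which we call $F$-curves and $F'$-curves. Choose $D$ in general position, with the fewest crossings between the families and then with the fewest curves.

Each crossing maps to a line of intersection, and these lines cut each lifted surface into simply connected pieces. Suppose a curve meets the same line twice, or is closed and has a crossing. Then two consecutive crossings on it map to the same line. A homotopy within the lifted surface removes both. So this does not happen. A closed curve without crossings can be capped off in its piece and removed. Hence all the curves are arcs.

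An $F$-arc has both ends on $\sigma'$, and it cuts off a disk disjoint from $\sigma$, which we call a {\em cap}. The complement of the maximal $F$-caps maps into $U$. Thus a maximal cap lies on the upper side of its arc. The same holds for $F'$, with $\sigma$ and $\sigma'$ exchanged. It is enough to show that the arcs $J$ and $J'$ of a maximal $F$-cap and a maximal $F'$-cap never cross. For then all maximal caps are disjoint, and their complement contains the required path.

Suppose $J$ and $J'$ cross. They map to lifts $\Pi$ and $\Pi'$. Orient each arc so that its cap is on the left. Let $w,w'$ be two common points, mapping to lines $l\ne l'$. Orient $l$ so that, within $\Pi$, the upper side of $\Pi'$ is on its left. Then within $\Pi'$ the lower side of $\Pi$ is on its left. By Lemma \ref{sides}, the subarc of $J$ from $w$ to $w'$ starts above $\Pi'$ if and only if the subarc of $J'$ from $w$ to $w'$ starts below $\Pi$. On the other hand, in the disk $D$, the arc $J$ crosses to the left of $J'$ at $w$ if and only if $J'$ crosses to the right of $J$. Therefore $w'$ comes after $w$ on $J$ if and only if it does so on $J'$.

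In particular the same crossing $w$ is first on both arcs. Their initial subarcs up to $w$ form an arc $J''$ from $\sigma'$ to $\sigma$, which separates $D$. The remaining parts of $J$ and $J'$ leave $w$ on the same side of $J''$, and they never meet $J''$ again. But each cap lies to the left of its arc, so $J$ ends on the left of $J''$ and $J'$ ends on the right. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isotopic}]
Choose lifts of $\alpha$ and $\alpha'$ which both join $u$ to $v$. We use induction on the number of curves of $F\cap F'$. If there are none, Lemma \ref{disjoint} gives the result.

Otherwise, let $F^i$ and $F'^{\,i}$ be the lifts to the infinite cyclic cover, numbered upward so that the chosen arcs project into $F^0$ and $F'^{\,0}$. Exchanging up and down if necessary, we may assume that the largest $m$ for which $F'^{\,m}$ meets $F^0$ satisfies $m\ge0$. Let $G_-$ and $G_+$ be the frontiers of the intersection and of the union of the lower halves determined by $F^0$ and $F'^{\,m}$.

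The surface $G_-$ lies between $F^{-1}$ and $F^0$, and $G_+$ lies between $F'^{\,m}$ and $F'^{\,m+1}$. So each embeds in $X$, and its component with boundary is a Seifert surface. Neither has a sphere component, and $\chi(G_-)+\chi(G_+)=2\chi(F)$. Hence both Seifert surfaces have minimal genus. Let $G$ be the one in $G_-$, pushed slightly downward. It is disjoint from $F$, and it meets $F'$ in fewer curves than $F$ does.

Define $U$ and $U'$ using $F^0$ and $F'^{\,m}$. Points far down in $u$ and $v$ are joined in $U$ by means of $\alpha$. Since $m\ge0$, they are joined in $U'$ by means of $\alpha'$. By Lemma \ref{connected} they are joined in $U\cap U'$. Points far up in $u$ and $v$ are joined outside $U$, again by means of $\alpha$. The frontier of $U\cap U'$ has one component meeting $u$, and it separates the lower part of $u$ from the upper part. So it also separates the lower part of $v$ from the upper part, and therefore meets $v$.

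Thus a lift of $G$ meets both $u$ and $v$. By Lemma \ref{disjoint} we may replace $\alpha\subset F$ by a homotopic arc in $G$ with an isotopic crossing circle. The induction hypothesis for $G$ and $F'$ completes the proof.
\end{proof}

\section{Summary}\label{summary}

Every unknotting crossing change of a knot of genus $g\ge2$ has a Hopf arc of length at most $C_0g^{26}$ in the outer hyperbolic piece of the knot exterior. The homotopy class of this arc determines the crossing circle, whichever minimal genus Seifert surface contains it. The cusp has area $O(g)$, so the number of unknotting crossing changes is bounded in terms of $g$ alone.

We do not claim that the bound is sharp. The exponent $26$ comes from the pigeonhole argument in Lemma \ref{bridges}, and the exponential comes from counting all short arcs, whether or not they lie on a Seifert surface. We do not know whether the number of unknotting crossing changes is bounded by a polynomial in the genus.

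\end{document}
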